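# Rigid surfaces with prescribed fundamental group and Kuranishi space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth projective surface over $\overline{\mathbb Q}$ is dominated by an infinitesimally rigid surface with ample canonical class and the same fundamental group. In particular, simply connected infinitesimally rigid surfaces of general type exist, which answers a question of Bauer and Catanese. More generally, the Kuranishi space can be prescribed to be any germ defined over $\overline{\mathbb Q}$, with no extra smooth factor.

## 1. Introduction

Let $\mathrm{Def}(S)$ denote the Kuranishi space of a compact complex manifold $S$. Then $S$ is *rigid* exactly when $\mathrm{Def}(S)$ has dimension zero [BC, §2]. It is *infinitesimally rigid* when $H^1(S,T_S)=0$.

Bauer and Catanese observed that all rigid surfaces of general type known to them were aspherical. They asked [BC, Question 1.5.A]:

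> Does there exist an infinitesimally rigid surface of general type which is not a $K(\pi,1)$?

The best previous results known to me are the following.

* Frapporti and Gleissner [FG] answered the analogous question in every dimension $\ge3$. They note that it remains open for surfaces.
* Bauer and Pignatelli [BP] constructed rigid surfaces that are not infinitesimally rigid, solving a problem of Morrow and Kodaira. These surfaces contain $(-2)$-curves, so they are not aspherical.
* Böhning, von Bothmer and Pignatelli [BBP] constructed a surface with ample canonical class and Kuranishi space $\operatorname{Spec}\mathbb C[x]/(x^2)$.
* Vakil [Va] realized every singularity of finite type over $\mathbb Z$ on a deformation space of surfaces, but only up to smooth factors. As [BBP] points out, this does not produce rigid surfaces.

I know of no earlier simply connected rigid surface of general type. We prove the following.

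**Theorem.** *Let $Y$ be a smooth connected projective surface defined over $\overline{\mathbb Q}$. Let $V$ be the analytic germ of a finite type $\overline{\mathbb Q}$-scheme at a closed point. There are smooth projective surfaces $S$, of arbitrarily large Picard number, with surjective morphisms $S\to Y$ such that:*

1. *$K_S$ is ample;*
2. *$\mathrm{Def}(S)\cong V$;*
3. *$\pi_1(S)\to\pi_1(Y)$ is an isomorphism.*

**Corollary A.** *There are infinitely many simply connected infinitesimally rigid surfaces with ample canonical class. In particular, the question of Bauer and Catanese has a positive answer.*

**Corollary B.** *Let $\pi$ be a group and $A$ a finite local $\mathbb C$-algebra. There is a rigid surface of general type with fundamental group $\pi$ and Kuranishi space $\operatorname{Spec}A$ if and only if $\pi$ is the fundamental group of a smooth projective variety and $A$ is defined over $\overline{\mathbb Q}$.*

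**Method.** Our use of the normal sheaf parallels an argument of Pignatelli and Polizzi [PP, §2]. They view a quotient of a product of curves as a non-Galois cover branched along a rigid curve. The normal sheaf of the cover is a line bundle on the ramification curve and has no sections. Thus the cover adds no parameters, and they show that their surface has exactly the deformations of the underlying genus 2 curve.

Our construction is based on a line arrangement. Tangency conditions kill the sections of the normal sheaf of a non-Galois cover $Y\to\mathbb P^2$. We then take a cover of exponent 3 of a blow-up of $Y$, branched only along curves that add no parameters.

The use of abelian covers over arrangements follows [Va, BBP]. The new ingredient is a long rigid sequence of nested triangles, suitably labelled, which supplies positivity and also controls the fundamental group. Nested medial triangles appear in [BC] as iterated Campedelli–Burniat configurations.

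## 2. Conventions and quoted results

An *arrangement* is a finite set $\Lambda$ of lines in $\mathbb P^2$ defined over $\overline{\mathbb Q}$. We also write $\Lambda$ for their union. A *vertex* lies on at least two lines, a *node* on exactly two, and a *multiple point* on at least three.

Let $\mathrm{Real}(\Lambda)$ be the germ at $\Lambda$ of the subscheme of $(\mathbb P^{2\vee})^\Lambda$ defined by the determinants of the concurrent triples. A *general* choice is one outside a proper Zariski closed set depending on all earlier choices.

Besides standard vanishing theorems, we use the following results.

**(Q1) General projections** [CF, Theorem 1.1]. A general projection of a smooth surface to $\mathbb P^2$, of degree $\geq2$, has a smooth irreducible ramification curve. Its branch curve is irreducible with only nodes and cusps. Over a smooth point of the branch curve there is one ramification point, and it is simple.

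**(Q2) Universality** [LV, main theorem and §2.1]. Every point of a finite type $\mathbb Z$-scheme lies in the image of a smooth morphism from an incidence scheme. Here an incidence scheme parametrizes distinct points and distinct lines of $\mathbb P^2$ with prescribed incidences and non-incidences. Four of the points form the standard frame, and every vertex is among the points.

**(Q3) Abelian covers** [Pa; BBP, §2]. Let $f:S\to W$ be a normal cover of a smooth projective surface with group $G=\mathbb F_3^k$, generated by inertia. Suppose that the branch divisor $D$ has simple normal crossings and that components which meet have distinct inertia groups. Then $S$ is smooth and $K_S\equiv f^*(K_W+\frac23D)$.

Write $f_*\mathcal O_S=\bigoplus_\chi L_\chi^{-1}$. Near a general point of a component $C=\{u=0\}$ of $D$, the sheaf $L_\chi^{-1}$ is generated by $u^{a_C/3}$, with $a_C\in\{0,1,2\}$. Let $D_\chi$ be the sum of the components with $a_C\ne2$. If $H^0(T_S)=H^0(T_W)=0$ and
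$$H^1\big(W,T_W(-\log D_\chi)\otimes L_\chi^{-1}\big)=0\quad\text{for all }\chi\ne0,$$
then $\mathrm{Def}(S)\cong\mathrm{Def}(W,D)$. The right side parametrizes deformations of $W$ together with all components of $D$.

**(Q4) Nori's lemma** [No, Lemma 1.5]. Let $U\to\mathbb A^1$ be a morphism from a smooth connected variety, with connected general fibre $F$. If the morphism is smooth at some point of every fibre, then $\pi_1(F)\to\pi_1(U)$ is surjective.

Fix a general projection $\varphi:Y\to\mathbb P^2$ over $\overline{\mathbb Q}$, of degree $d\geq2$. Let $R$ be its ramification curve and $B$ its branch curve, and put $H=\varphi^*\mathcal O(1)$. The curve $B$ is not a line, since $\mathbb A^2$ is simply connected. Because $R$ is smooth, the normal sheaf
$$\mathcal N_\varphi=\operatorname{coker}(T_Y\to\varphi^*T_{\mathbb P^2})$$
is a line bundle on $R$.

Fix also positive integers $c,u_1,u_2$ such that $K_Y+cH$ is ample and there is an exact sequence
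$$\mathcal O_Y(-u_2H)^{\oplus k_2}\to\mathcal O_Y(-u_1H)^{\oplus k_1}\to\Omega^1_Y\to0. \tag{1}$$

## 3. The arrangement

### Step 1. Encoding $V$

**Lemma 1.** *There are disjoint arrangements $M$ and $T$ such that:*

* **(M1)** *the subgerm of $\mathrm{Real}(M\cup T)$ on which the lines of $T$ are constant is isomorphic to $V$;*
* **(M2)** *$M$ can be ordered so that each of its lines passes through a vertex of the arrangement formed by $T$ and the preceding lines.*

*Proof.* Spread $V$ out over $\mathbb Z$ and apply (Q2). Releasing the frame and forgetting the marked points changes only smooth factors. Adding a general line multiplies the realization space by $\mathbb C^2$. We therefore obtain an arrangement $M'$ with
$$\mathrm{Real}(M')\cong V\times(\mathbb C^m,0),$$
in which every line contains at least two vertices.

Choose two general lines through each vertex. Requiring the moving vertex to stay on one of these fixed lines is one equation. These equations generate the maximal ideal of $\mathrm{Real}(M')$. Choose $m$ of them whose differentials are independent on $0\times\mathbb C^m$, and put the corresponding lines in $T$. By the implicit function theorem they cut out a germ isomorphic to $V$.

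For each $\ell\in M'$, add three general lines $l_1,l_2,l_3$ to $T$. Let $\ell^*$ join $\ell\cap l_1$ to $l_2\cap l_3$. Let $M$ consist of the lines $\ell^*$, followed by the lines of $M'$. Each $\ell^*$ is determined by $\ell$ and imposes no new condition. Both properties follow. ∎

### Step 2. Tangent lines

Move $M\cup T$ by a general projectivity. Its lines are then transversal to $B$, and none of its vertices lies on $B$.

Choose a nonempty set of more than $\deg\mathcal N_\varphi$ general points $w_i\in R$. Add to $T$ the tangent line $\tau_i$ to $B$ at $\varphi(w_i)$, and a general line $\tau_i'$ through that point. The line $\tau_i$ is simply tangent there and transversal to $B$ elsewhere. In local coordinates $\varphi(u,v)=(u,v^2)$, so $\varphi^{-1}(\tau_i)$ has an ordinary double point at $w_i$, and $\varphi^{-1}(\tau_i\cup\tau_i')$ has an ordinary triple point.

Add nine more general lines to $T$, and call them *special*. Properties (M1) and (M2) still hold.

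Now choose coordinates on $\mathbb P^2$ in which $B\cup M\cup T$ has no $\mathbb Q$-point. To see that this is possible, let $F$ be its equation, defined over a number field $k$. Take a $3\times3$ matrix $\gamma$ of algebraic numbers such that the monomials of degree $\le\deg F$ in its entries are linearly independent over $k$. Then $\gamma$ is invertible and $F(\gamma v)\neq0$ for all $v\in\mathbb Q^3\setminus0$. From now on, *rational* means defined over $\mathbb Q$ in these coordinates.

### Step 3. Tying $T$ to rational lines

We use von Staudt's construction. For a finite set $X\subset\overline{\mathbb Q}$ containing $0,\pm1$, let $\Gamma$ consist of $T$, the line at infinity, and the lines
$$x=t,\qquad y=t,\qquad x+y=t,\qquad y=tx\qquad(t\in X).$$
Its *frame* consists of the line at infinity and the lines $x=0$, $y=0$, $x+y=1$.

We choose $X$ so that a first-order deformation of $\Gamma$ fixing the frame is constant. In such a deformation the centres of the four pencils stay fixed. The incidences at $(t,0)$, $(0,t)$ and $(1,t)$ show that the parameter $t$ becomes $t+\epsilon\xi(t)$, with the same function $\xi$ in all four pencils. The incidences at $(s,t)$ and $(s,st)$ give
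$$\xi(s+t)=\xi(s)+\xi(t),\qquad \xi(st)=s\xi(t)+t\xi(s),$$
whenever the arguments lie in $X$.

Start with a finite set $X_0$ such that every line of $T$ contains two points of $X_0^2$. For each $\alpha\in X_0$, let $p_\alpha\in\mathbb Z[t]$ be its minimal polynomial. Let $X$ consist of $X_0\cup\{0,\pm1\}$ and all intermediate results in computing each $p_\alpha(\alpha)$ by additions and multiplications. Then $p_\alpha'(\alpha)\xi(\alpha)=0$. Hence $\xi=0$ on $X$, and the lines of $T$ are fixed too.

No line of $\Gamma$ belongs to $M$, since each lies in $T$ or contains a rational point.

For $i=1,2$ in turn, choose a general pair $(a_i,\gamma_i)$ consisting of a rational line and a rational projectivity fixing that line pointwise. Add $a_i$ and $\gamma_i\Gamma$ to the arrangement. Call the result $\Lambda_0$.

For a fixed line $\ell$ and a fixed point $p$, the line $\gamma_i\ell$ and the point $\gamma_ip$ are general. Also $a_i\cap\gamma_i\ell=a_i\cap\ell$ is a general point of $\ell$. So at each of the two stages:

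* the new lines are transversal to $B$;
* they avoid the singular points of the union of $B$ and the earlier lines;
* no two of them meet on $B\cup M$.

In particular, no multiple point of $\Lambda_0$ lies on two special lines.

Let $\mu\geq3$ be the largest multiplicity of a point on $\varphi^{-1}(\Lambda_0)$. Fix $r$ with
$$r>|\Lambda_0|,\qquad 3^r>1+\max(d,u_1,u_2,c\mu). \tag{2}$$
Add general rational lines to obtain an arrangement $\Lambda_1$ of exactly $3^{r+1}$ lines. This creates no new multiple points.

### Step 4. The grid

Choose a general rational line $\ell_\infty$ and general rational points $P_1,P_2,P_3$ on it. On $\mathbb A^2=\mathbb P^2\setminus\ell_\infty$, choose rational affine functions $x_1,x_2,x_3$ with sum zero, such that the lines $x_j=\text{const}$ pass through $P_j$. Choose their common zero $O$ off $B\cup\Lambda_1$. Rescale them so that every rational line of $\Lambda_1$ contains an integer point, and hence infinitely many.

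Let $\Xi\subset\mathbb A^2$ be the finite set consisting of the singular points of $B\cup\Lambda_1$ and the points of $B$ whose tangent passes through some $P_j$. Choose an odd prime $q$ that exceeds the absolute values of all the numbers $x_j(p)$, $p\in\Xi$, and divides the numerator of no nonzero rational one. Put
$$I=\{t\in\mathbb Z:q\le|t|\le q'\},\qquad t_k=q(-1/2)^k\quad(k\ge0).$$
Here $q'\ge10q$ is so large that each rational line of $\Lambda_1$ contains two points with $x_1,x_2\in I$.

The *grid lines* are
$$x_j=t,\qquad j=1,2,3,\quad t\in I\cup\{t_1,\dots,t_N\}.$$
Let $\Lambda$ consist of $\Lambda_1$, $\ell_\infty$ and the grid lines. We take $N$ large, with $n=|I|+N$ divisible by 3. **All earlier choices are independent of $N$.** The word "bounded" and the symbol $O(1)$ refer to $N\to\infty$.

Grid lines avoid $\Xi$, and two grid lines meet in a rational point. This gives the following facts.

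* The only vertices of $\Lambda$ on $B$ are the nodes $\varphi(w_i)$. Elsewhere all lines are transversal to $B$.
* No grid line passes through a vertex of $\Lambda_1$, and grid lines meet the lines of $T$ in nodes.
* Lines outside $M\cup T$ meet the lines of $M$ in nodes.

Suppose that three grid values sum to zero and are not all integers. By the 2-adic valuation, they are $t_k,t_k,t_{k-1}$ in some order.

Moreover, a line of $\Lambda_1$ contains only finitely many vertices of the infinite grid ($N=\infty$). Indeed, each $x_j$ is injective on such a line, so infinitely many grid vertices on it would accumulate at $O$.

Hence there is $k_0\geq1$, independent of $N$, such that the lines $x_j=t_k$ with $k\ge k_0$ meet $\Lambda_1$ only in nodes. Call these lines *deep*. The *deep points* are the points $(t_k,t_k,t_{k-1})$ with $k_0<k\leq N$, and their permutations. We have:

* each deep point lies on exactly three lines, all deep, and on one of the three *medians* $x_i=x_j$;
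* each line of $\Lambda$ contains at most three deep points;
* all other multiple points lie in a finite set independent of $N$, and have bounded multiplicity except for $P_1,P_2,P_3$.

**Lemma 2.**

(a) *The functor of infinitesimal deformations of $\Lambda$ in $\mathrm{Real}(\Lambda)$, modulo projectivities, is represented by $V$. Each deformation has a unique representative in which $\Lambda\setminus M$ is constant.*

(b) *$\Lambda$ can be ordered, starting with $\ell_\infty$, $x_1=q$, $x_2=q$, so that each later line passes through the intersection of two earlier ones.*

*Proof.* (a) Consider a first-order deformation of $\Lambda\setminus M$. After a projectivity, $\ell_\infty$ and the $P_j$ are fixed. The grid lines become $x_j=t+\epsilon\xi_j(t)$, where
$$\xi_1(a)+\xi_2(b)+\xi_3(-a-b)=0$$
whenever all three arguments are grid values.

If $a,a+1,b,b+1,a+b+1\in I$, it follows that
$$\xi_1(a+1)-\xi_1(a)=\xi_2(b+1)-\xi_2(b).$$
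Since $q'\ge10q$, for every $a$ with $a,a+1\in I$ there is a $b$ that works both for $a$ and for $q$. By symmetry, all consecutive differences of all three functions equal one constant $\kappa$.

Thus $\xi_j(t)-\kappa t$ is constant on each half of $I$. The triples $(q,q,-2q)$ and $(-q,2q,-q)$, and their permutations, show that the two constants agree. After a homothety and a translation, all $\xi_j$ vanish on $I$. The three equations
$$\xi_i(t_k)+\xi_j(t_k)+\xi_l(t_{k-1})=0,\qquad\{i,j,l\}=\{1,2,3\},$$
then give $\xi_j(t_k)=0$ by induction on $k$.

Every rational line of $\Lambda_1$ contains two grid vertices, so it is fixed. This includes $a_i$ and the frame of $\gamma_i\Gamma$. By Step 3, all of $\gamma_i\Gamma$ is fixed. Each $\ell\in T$ passes through the two points $a_i\cap\gamma_i\ell$, so it is fixed too.

By induction on length, a deformation over any Artin ring can be normalized so that $\Lambda\setminus M$ is constant. The normalization is unique, because $\Lambda\setminus M$ contains four lines in general position. The remaining equations are those of (M1).

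(b) Take first the pencils through $P_1$ and $P_2$, then $x_3=-2q$, then the rest of the third pencil. Continue with the rational lines of $\Lambda_1$, the remaining lines of $\gamma_i(\Gamma\setminus T)$, the lines of $\gamma_iT$, and the lines of $T$. End with $M$, using (M2). ∎

## 4. The surface

### Labels

Let $G=\mathbb F_3^r\times\mathbb F_3^2$. Put $v_1=(1,0)$, $v_2=(0,1)$, $v_3=(-1,-1)$, and
$$G_j=\mathbb F_3^r\times\{v_j\},\qquad G_*=G_1\cup G_2\cup G_3.$$
Any two distinct elements of $G_*$ are linearly independent. Choose independent $e,e'\in\mathbb F_3^r\times0$, and set
$$g_1=(0,v_1),\qquad g_2=(0,v_2),\qquad g_3=e+(0,v_3).$$
These span a three-dimensional space $U$ with $|U\cap G_*|=9$.

Choose a bijection $g\mapsto\ell_g$ from $G_*$ to $\Lambda_1$ with two properties. The special lines correspond to $U\cap G_*$. The other lines of $\Lambda_0$ correspond to elements that are linearly independent modulo $U$, which is possible by (2).

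Give $\ell_g$ the label $-g$, and give $\ell_\infty$ the label $e$. In the $j$-th pencil, give the label $g_j$ to each grid line that is not deep. Label the deep lines of that pencil by elements of $G_j$ so that:

* **(L1)** each element of $G_j$ occurs $n/3^r+O(1)$ times;
* **(L2)** each triple in $G_1\times G_2\times G_3$ with sum zero occurs at a deep point;
* **(L3)** the labels of the grid lines in the three pencils sum to $-e$, $e'$ and $-e'$ respectively.

To achieve this, use a bounded number of deep lines for (L2), distribute the other labels evenly, and adjust the last label in each pencil. The adjustment is possible because $3\mid n$. Since $\sum_{g\in G_*}g=0$, the labels of all lines of $\Lambda$ sum to zero.

A grid line labelled $g$ meets $\ell_g$ in a node, because either the grid line is deep or $\ell_g$ is special. Call these nodes *cancelling*.

### The cover

Let $\beta:W\to Y$ be the blow-up of the points $w_i$ and of all points over multiple points and cancelling nodes. Write $E_P$ for the exceptional curves and $E=\sum E_P$. We also write $H$ for its pullbacks. The reduced total transform of $\varphi^{-1}(\Lambda)$ has simple normal crossings.

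Label each component of the strict transform of $\varphi^{-1}(\ell)$ by the label of $\ell$. Label $E_P$ by the sum of the labels of the branches through $P$. Let $D$ be the sum of the curves with nonzero label.

**Lemma 3.** *Two components of $D$ that meet have independent labels.*

*Proof.* This is clear over a node that is not cancelling, at points that are not blown up. Over a cancelling node, $E_P$ has label zero. The other cases are as follows.

* At $w_i$ the branches have labels $g,g,g'$, with $g,g'$ independent. The exceptional label is $2g+g'$.
* Over $P_1,P_2,P_3$ the exceptional labels are $0$, $e+e'$, $e-e'$. The last two are independent of $e$ and of each element of $G_*$.
* At an affine point on three grid lines and no other line, the sum lies in $\mathbb F_3^r\times0$. It is zero or independent of each summand.
* At a multiple point of $\Lambda_1$ the labels are linearly independent, since at most one line is special.
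* Any remaining multiple point lies on one line $\ell_g$ and on two or three grid lines, none of them deep. The point is rational, so $\ell_g$ is not special. Hence $g\notin U$, and the labels are linearly independent. ∎

For $\chi\in\operatorname{Hom}(G,\mathbb F_3)$, define the *weight* $a_\ell\in\{0,1,2\}$ as the value of $\chi$ on the label of $\ell$. Then $\sum a_\ell=3h$ for an integer $h$. Let $f_\ell$ be an equation of $\ell$, and fix a linear form $f_0$. Adjoin to $\mathbb C(Y)$ the cube roots of the functions
$$f_0^{-3h}\prod_\ell f_\ell^{a_\ell}$$
for all $\chi$. Let $f:S\to W$ be the normalization of $W$ in this field.

The labels generate $G$. By Kummer theory, $f$ is a connected $G$-cover with branch divisor $D$, and the inertia groups are generated by the labels. By Lemma 3 and (Q3), $S$ is smooth. The divisors of the cube roots give
$$L_\chi=hH-\sum_Pm_PE_P,\qquad m_P=\Big\lfloor\tfrac13\sum_{\text{branches at }P}a_\ell\Big\rfloor. \tag{3}$$
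The Picard number of $S$ is at least that of $W$, so it tends to infinity with $N$.

**Proposition 4.** *For large $N$, $K_S$ is ample.*

*Proof.* We apply Nakai's criterion to $\mathcal K=K_W+\frac23D$. Each $E_P$ either meets at least three other components of $D$, or is not in $D$ and meets two. In both cases $\mathcal K\cdot E_P\ge\frac13$.

A non-exceptional component $C$ of $D$ has $C^2\le d$, by the Hodge index theorem. By adjunction,
$$\mathcal K\cdot C\ge-2-\tfrac d3+\tfrac23(D-C)\cdot C.$$
If $C$ lies over $\ell_\infty$, then $(D-C)\cdot C\ge3^{r+1}$. Otherwise this number tends to infinity with $N$. So $\mathcal K\cdot C>0$.

Finally, (2) shows that
$$\Theta=E+\tfrac23D-\frac{c}{3^{r+1}}\sum_{\ell\in\Lambda_1}\beta^*\varphi^*\ell$$
is effective. It is supported on $D\cup E$, and $\mathcal K\equiv\beta^*(K_Y+cH)+\Theta$. Hence $\mathcal K$ is positive on all other curves, and $\mathcal K^2>0$. ∎

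## 5. A vanishing theorem

Fix $\chi\ne0$ and put $L=L_\chi$. Let $b_j$ be the common value of $m_P$ over $P_j$, and put $h_0=h-b_1-b_2-b_3$.

Consider the average values of $\chi$ on $G_1,G_2,G_3$, with values taken in $\{0,1,2\}$. If $\chi$ is nonzero on $\mathbb F_3^r\times0$, the averages are $(1,1,1)$. Otherwise they are $(1,1,1)$, $(2,2,2)$, or a permutation of $(0,1,2)$. By (L1),
$$b_1+b_2+b_3\ge n-O(1),\qquad b_j\ge n/3-O(1)\ \text{ for at least two }j. \tag{4}$$
The same observation for $-\chi$ shows that the weights of the lines of $\Lambda_1$ sum to at least $3^{r+1}$. By (3), $3h_0\ge3^{r+1}-2a_{\ell_\infty}$. Together with the trivial upper bound this gives
$$3^r-1\le h_0\le2\cdot3^r+2. \tag{5}$$

**Lemma 5.** *For large $N$, every non-exceptional component $C$ of $D$ satisfies $L\cdot C>d$.*

*Proof.* Over $\ell_\infty$ we have $L\cdot C=dh_0>d$. Over a grid line of the $j$-th pencil, $L\cdot C\geq d(h-b_j)-O(1)$. Over $\ell_g$ there are $n/3^r+O(1)$ cancelling nodes, each with $m_P\le1$, so
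$$L\cdot C\ge(H\cdot C)(h-n/3^r)-O(1).$$
The last two bounds tend to infinity by (4). ∎

**Lemma 6.** *For large $N$, $u\in\{u_1,u_2\}$ and $i>0$, we have $H^i(W,K_W+L-uH)=0$.*

*Proof.* For $i=2$, use Serre duality and $h>u$. For $i=1$, we reduce to polynomial interpolation.

Let $W_0$ be the blow-up of $Y$ at the points over $P_1,P_2,P_3$ only. Let $F_j$ be the fibre at infinity of $x_j:W_0\to\mathbb P^1$. Put
$$\mathcal A_0=K_{W_0}+(h_0-u)H,\qquad\mathcal A=\mathcal A_0+\sum b_jF_j.$$
By (2), (5) and Kawamata–Viehweg vanishing, $H^1(\mathcal A)=0$.

The direct image of $K_W+L-uH$ on $W_0$ is $\mathcal A\otimes\mathcal I_Z$, and its higher direct images vanish. Here $Z$ is the finite subscheme of $Y^\circ=\varphi^{-1}(\mathbb A^2)$ defined by $\mathfrak m_P^{m_P-1}$ at the blown-up points $P\in Y^\circ$ with $m_P\ge2$. It suffices to show that $H^0(\mathcal A)\to H^0(\mathcal A|_Z)$ is surjective.

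Cancelling nodes do not contribute to $Z$. Hence $Z\subset\varphi^{-1}(Z_1\sqcup Z_2)$, where $Z_1\subset\mathbb A^2$ is a finite scheme independent of $N$, and $Z_2$ is the reduced set of deep points with weights $(2,2,2)$.

Renumber so that (4) holds for $b_1$ and $b_2$. By (5), there are only finitely many possibilities for $\mathcal A_0$. Choose finitely many generators of the $\mathbb C[x_1,x_2]$-module $H^0(Y^\circ,\mathcal A_0)$. The support of $F_1+F_2$ is $W_0\setminus Y^\circ$, so these generators extend to sections of $\mathcal A_0+k(F_1+F_2)$, with $k$ bounded. Thus $H^0(\mathcal A)$ contains their products with all elements of
$$\mathcal P=\big\langle x_1^{i_1}x_2^{i_2}x_3^{i_3}: i_1\le b_1-k,\ i_2\le b_2-k,\ i_3\le b_3\big\rangle.$$
Since $Y^\circ$ is affine, it is enough to show that $\mathcal P$ surjects onto $\mathcal O(Z_1\sqcup Z_2)$.

For large $N$, the space $\mathcal P$ contains all polynomials up to any fixed degree. So it surjects onto $\mathcal O(Z_1)$. Given $Q\in Z_2$, we now find an element of $\mathcal P$ vanishing on $Z_1$ and on $Z_2\setminus\{Q\}$, but not at $Q$.

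Let $\Delta$ be the median containing $Q$. There is a polynomial of bounded degree that vanishes on $Z_1$ and on the other two medians, but not at $Q$. Each $x_j$ is injective on $\Delta$, and the $j$-th pencil has at most $(3b_j+2)/2$ lines of weight 2. Averaging over $j$ gives
$$|Z_2\cap\Delta|\le\tfrac12(b_1+b_2+b_3)+1.$$
For each $Q'\in Z_2\cap\Delta$ other than $Q$, multiply the polynomial by one factor $x_j-x_j(Q')$. Any $j$ may be used. The degree bounds defining $\mathcal P$ allow $b_1+b_2+b_3-O(1)$ such factors, which is enough for large $N$. ∎

**Proposition 7.** *For large $N$ and all $\chi\neq0$, we have $H^1(T_W(-\log D_\chi)\otimes L_\chi^{-1})=0$.*

*Proof.* By Serre duality, we must show that $H^1(\Omega^1_W(\log D_\chi)(K_W+L))=0$. Let $D'$ be the non-exceptional part of $D_\chi$. There is a filtration
$$\beta^*\Omega^1_Y=\Omega^1_W(\log E)(-E)\subset\Omega^1_W(\log(D'+E))(-E)\subset\Omega^1_W(\log D')\subset\Omega^1_W(\log D_\chi).$$
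Its graded pieces are
$$\beta^*\Omega^1_Y,\qquad\bigoplus_{C\subset D'}\mathcal O_C(-E),\qquad\bigoplus_P\Omega^1_{E_P}(D'\cap E_P),\qquad\bigoplus_{E_P\subset D_\chi}\mathcal O_{E_P}.$$
We check that each has vanishing $H^1$ after twisting by $K_W+L$.

*First piece.* Pull back (1). Apply Lemma 6 with $(i,u)=(1,u_1)$ and $(2,u_2)$.

*Second piece.* It suffices that $L\cdot C>(C+E)\cdot C$. If $\bar C=\beta(C)$ has multiplicity $\mu_P$ at $P$, then
$$(C+E)\cdot C=\bar C^2-\sum\mu_P(\mu_P-1)\le d.$$
So Lemma 5 applies.

*Third piece.* The twisted degree on $E_P$ is $k'+m_P-3$, where $k'$ counts the branches at $P$ of weight different from 2. We need $k'+m_P\ge2$.

At a cancelling node the weights are $(0,0)$, or $(1,2)$ in some order, and equality holds. Otherwise there are at least three branches. If at most one has weight 2, then $k'\ge2$. If exactly two do, then $k'\ge1$ and $m_P\ge1$. If at least three do, then $m_P\ge2$.

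*Fourth piece.* The twisted degree is $m_P-1\ge-1$. ∎

## 6. The Kuranishi space

We have $H^0(T_S)=0$, since $K_S$ is ample.

Also $H^0(T_W)=0$. Indeed, the curves over grid lines have negative self-intersection, so a vector field on $W$ is tangent to them. It therefore descends along each fibration $x_j:W\to\mathbb P^1$ to a field with at least three zeros. So it annihilates $x_1$ and $x_2$, and must vanish.

By (Q3) and Proposition 7, $\mathrm{Def}(S)\cong\mathrm{Def}(W,D)$. We now identify the latter with $V$.

Let $A$ be a local Artin $\mathbb C$-algebra, and consider a deformation of $(W,D)$ over $A$. The $(-1)$-curves $E_P$ deform uniquely and can be blown down in the family; compare the proof of [Va, Proposition 3.2]. We obtain a deformation $Y_A$ of $Y$, sections $P_A$ through the blown-up points, and relative Cartier divisors $C_{\ell,A}$ deforming $\varphi^*\ell$. Each divisor has along $P_A$ the multiplicity that $\varphi^*\ell$ has at $P$.

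**Lemma 8.** *Let $\ell_1,\ell_2,\ell_3\in\Lambda$ be distinct concurrent lines. The three divisors $C_i=C_{\ell_i,A}$ are linearly equivalent, and the equation of $C_3$ is an $A$-linear combination of those of $C_1$ and $C_2$.*

*Proof.* The common point is not on $B$. So any two of the $C_i$ intersect in the same scheme $Z_A$, a union of $d$ disjoint sections. Hence $\mathcal O(C_1-C_2)$ is trivial on $C_3$. It is also trivial on $Y$.

The curve $\varphi^*\ell_3$ is reduced and connected, and $H^1(\mathcal O_Y)\to H^1(\mathcal O_{\varphi^*\ell_3})$ is injective by Kodaira vanishing. Induction on the length of $A$ now shows that $\mathcal O(C_1-C_2)$ is trivial. By symmetry, all the $C_i$ belong to one line bundle $\mathcal H$.

Kodaira vanishing also gives $H^1(Y_A,\mathcal H^{-1})=0$. The last assertion follows from the Koszul sequence
$$0\to\mathcal H^{-1}\to\mathcal O_{Y_A}^{\oplus2}\to\mathcal H\otimes\mathcal I_{Z_A}\to0.\qquad∎$$

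**Proposition 9.** $\mathrm{Def}(W,D)\cong V$.

*Proof.* By Lemma 8, the divisors over $\ell_\infty$, $x_1=q$ and $x_2=q$ are linearly equivalent. Their equations define a deformation $\varphi_A:Y_A\to\mathbb P^2_A$ of $\varphi$, unique up to a projectivity.

By Lemmas 2(b) and 8, each $C_{\ell,A}$ is the pullback of a unique line $\ell_A$. By Lemma 8, concurrent lines stay concurrent. Lemma 2(a) therefore gives a morphism of functors
$$p:\mathrm{Def}(W,D)\to V.$$

Conversely, take a deformation of $\Lambda$ in which $\Lambda\setminus M$ is constant. Pull it back by the constant map $\varphi$. Blow up the constant sections $w_i$ and the sections over the multiple points and cancelling nodes; the latter exist because $\varphi$ is étale there. This defines
$$\iota:V\to\mathrm{Def}(W,D),\qquad p\circ\iota=\mathrm{id}.$$

We claim that $p$ is injective on tangent spaces. Take $A=\mathbb C[\epsilon]$ and an element of the kernel. We may assume that all the lines $\ell_A$ are constant. The deformation $(Y_A,\varphi_A)$, with fixed target, is classified by a section $\nu\in H^0(R,\mathcal N_\varphi)$ [Se, §3.4].

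Let $t$ be a local equation of $\tau_i$. Trivialize $Y_A$ near $w_i$, and write
$$t\circ\varphi_A=t\circ\varphi+\epsilon\,dt(\tilde\nu),$$
where $\tilde\nu$ is a local lift of $\nu$ to $\varphi^*T_{\mathbb P^2}$. This function vanishes along a section through $w_i$. Since $t\circ\varphi$ vanishes to order two at $w_i$, we get $dt(\tilde\nu(w_i))=0$. The kernel of $dt$ at that point is the image of $d\varphi$, so $\nu(w_i)=0$.

There are more than $\deg\mathcal N_\varphi$ points $w_i$. Hence $\nu=0$, and $Y_A$, $\varphi_A$ and all $C_{\ell,A}$ are constant. Each section $P_A$ is locally the intersection of two transversal constant curves, or the singular locus of a constant nodal curve. So it is constant too. This proves the claim.

The map $p^*$ on complete local rings is therefore surjective. It is injective because $\iota^*p^*=\mathrm{id}$. The two germs are thus formally isomorphic, and hence analytically isomorphic by Artin's theorem [Ar]. ∎

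## 7. The fundamental group

Let $\Pi$ be the quotient of $\pi_1(W\setminus D)$ by the cubes of all meridians of $D$. The labels define a surjection $\Pi\to G$. Since $S$ is smooth and $f$ has ramification index 3 along $D$,
$$\pi_1(S)=\ker(\Pi\to G).$$
Let $J\subset\Pi$ be the normal subgroup generated by the meridians. Then $\Pi/J=\pi_1(W)=\pi_1(Y)$. It suffices to prove that $J\to G$ is an isomorphism.

At an ordinary singular point of a curve, the *local group* is the fundamental group of a small ball minus the curve. The meridian of the exceptional curve of the blow-up is the *Hopf loop*. It is central in the local group and is a product of one meridian of each branch. It is trivial in $\Pi$ whenever the exceptional curve has label zero.

**Lemma 10.** *There is a neighbourhood of $O$, independent of $N$, with the following property for large $N$. At every point of $Y$ over a deep point in this neighbourhood, the local group has abelian image in $\Pi$.*

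*Proof.* Let $\Pi_0$ be the quotient of $\pi_1(\mathbb P^2\setminus(B\cup\Lambda))$ by the Hopf loops at cancelling nodes. Every conjugate of such a loop lifts under $\varphi$ to a closed loop that is trivial in $\Pi$. So it suffices to show that the local group downstairs has abelian image in $\Pi_0$.

Write $(x,y)=(x_1,x_2)$. Choose $s>0$ so that the bidisc $|x|,|y|\le2s$ misses $B\cup\Lambda_1$, and so that $s\ne|t|$ for every value $t$ of the infinite grid. Choose $0<\rho<s$ so small that:

* no such $|t|$ lies in $[s-\rho,s+\rho]$;
* the union of $B$, $\Lambda_1$ and the grid lines $x_2=t$, $x_3=t$ with $|t|>s$ is an unramified cover of $0<|x|<\rho$.

These choices are independent of $N$. Use $(i\rho/2,is)$ as base point, and take $\eta>0$ sufficiently small, depending on $N$.

For a grid value $a$ with $|a|<\rho/2$, define a loop $\alpha_a$ as follows. Keep $y=is$. Move $x$ straight to $a+2i\eta$, then down to $a+i\eta$, then once counterclockwise around $|x-a|=\eta$, and return along the same path. For a grid value $b$ with $|b|<s$, define $\alpha'_b$ in the same way, moving $y$ and keeping $x=i\rho/2$.

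*(i) The class of $\alpha_a$ in $\Pi_0$ depends only on the label of the line $x=a$.*

Let $\delta$ be the disc $|x|<\rho$ minus the nonpositive imaginary axis. Inside $\delta\times\{|y|\ge s\}$, the curve $B$ and the non-vertical lines form finitely many disjoint sections over $\delta$. These sections avoid $|y|=s$. Since $\delta$ is contractible, the complement of $B\cup\Lambda$ in this region is homeomorphic over $\delta$ to a product
$$(\delta\setminus\{\text{grid values}\})\times(\{|y|\ge s\}\setminus\text{a finite set}),$$
by a homeomorphism that is the identity on $|y|=s$.

Fix a meridian $\kappa_g$ of $\ell_g$ in the second factor. If $x=a$ has label $g$, then $\alpha_a\kappa_g$ is conjugate to the Hopf loop at its cancelling node. Hence $\alpha_a=\kappa_g^{-1}$ in $\Pi_0$.

*(ii) If $-a-b$ is not a grid value, then $\alpha_a$ and $\alpha'_b$ commute.*

Let $x$ and $y$ run independently along their loops. The resulting torus lies in the bidisc and misses the first two pencils. On it, $\operatorname{Im}(x+y)>0$ unless both coordinates are on the small circles. In that case $|x+y-a-b|\le2\eta$. So the torus misses the third pencil too.

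*(iii) Conclusion.*

Let $(a,b)$ be a deep point with $|a|<\rho/2$ and $|b|<s$. The line $y=b$ contains at most three affine multiple points. By (L1), for large $N$ there is a grid value $a'$ with $|a'|<\rho/2$, such that $x=a'$ has the same label as $x=a$ and $(a',b)$ is a node. By (i) and (ii), $\alpha_a$ and $\alpha'_b$ commute in $\Pi_0$.

Slide the base point along the two initial segments to $(a+2i\eta,b+2i\eta)$, shortening both loops as it moves. Throughout, $\operatorname{Im}(x+y)>0$. The loops become elements of the local group at $(a,b)$. Under $(x-a)/(y-b)$ they map to generators of $\pi_1(\mathbb P^1\setminus\{0,-1,\infty\})$. Together with the central Hopf loop, they therefore generate the local group. Its image is abelian. ∎

**Lemma 11.** *For large $N$ and each $g\in G_*$, some curve over a grid line labelled $g$ has a meridian that is central in $\Pi$.*

*Proof.* Say $g\in G_1$; the other cases are identical. By (L1), we can choose a deep line $x=a$ labelled $g$ whose affine multiple points are all deep points covered by Lemma 10.

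Consider the morphism
$$x:W\setminus(D\cup x^{-1}(\infty))\to\mathbb A^1.$$
Its general fibre is connected, and every fibre has a reduced component. Over a grid value, use an exceptional curve over the cancelling node. Over any other value, use the preimage of the line. By (Q4), the fundamental group of a general fibre surjects onto $\Pi$.

Let $\Delta$ be a small disc about $a$, and let $Y_\Delta$ be the part of $Y\setminus\varphi^{-1}(\Lambda)$ over $\Delta$. It contains a general fibre minus finitely many points. Hence $\pi_1(Y_\Delta)\to\Pi$ is surjective.

The curve over $x=a$ is smooth and connected, and the other branches meet it transversally. So $Y_\Delta$ is obtained from a product $(\Delta\setminus a)\times F$ by attaching the local complements at the points over the deep points. Here $F$ is that curve with finitely many points and discs removed, and each attachment is along a connected set.

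By van Kampen's theorem, $\pi_1(Y_\Delta)$ is generated by the group of the product and these local groups. The meridian coming from $\Delta\setminus a$ is central in the group of the product. It also belongs to each local group, whose image is abelian by Lemma 10. So it is central in $\Pi$. ∎

**Proposition 12.** *The map $J\to G$ is an isomorphism.*

*Proof.* Let $\mu_g$ be the central meridian given by Lemma 11. Meridians of an irreducible curve are conjugate. The relations at cancelling nodes show that every component over $\ell_g$ has meridian $\mu_g^{-1}$. They then show that every curve over a grid line labelled $g$ has meridian $\mu_g$.

The exceptional curves over $P_1$ have label zero. Their Hopf relations express the meridian over $\ell_\infty$ in terms of the $\mu_g$. Meridians of exceptional curves are products of meridians of branches. Hence $J$ is an $\mathbb F_3$-vector space generated by the $\mu_g$.

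Write $J$ additively, and put $\mu_j(a)=\mu_{(a,v_j)}$. By (L2), the Hopf relations at deep points include
$$\mu_1(a)+\mu_2(b)+\mu_3(-a-b)=0\qquad(a,b\in\mathbb F_3^r).$$
So $\mu_1(a)+\mu_2(b)$ depends only on $a+b$. It follows that
$$\mu_1(a)-\mu_1(0)=\mu_2(a)-\mu_2(0),$$
and that this is an additive function of $a$. Thus $J$ is generated by the image of this function together with $\mu_1(0)$ and $\mu_2(0)$. Therefore $\dim J\le r+2=\dim G$. Since $J\to G$ is surjective, it is an isomorphism. ∎

Propositions 4, 9 and 12 prove the Theorem.

## 8. Proofs of the corollaries

*Corollary A.* Take $Y=\mathbb P^2$ and let $V$ be a reduced point. Then $S$ is simply connected, and $H^1(T_S)$, the tangent space of $\mathrm{Def}(S)$, is zero. The surface is not a $K(\pi,1)$, since $H^4(S,\mathbb Z)\neq0$. The Picard numbers are unbounded, so there are infinitely many such surfaces. ∎

*Corollary B.* Let $\pi$ be the fundamental group of a smooth projective variety. By the Lefschetz theorem, or by taking a product with a projective space, it is the fundamental group of a smooth projective surface. Spread this surface out over a $\overline{\mathbb Q}$-variety and specialize. By Ehresmann's theorem, we obtain a surface $Y$ over $\overline{\mathbb Q}$ with $\pi_1(Y)\cong\pi$. Now apply the Theorem with $V=\operatorname{Spec}A$.

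Conversely, let $S$ be a rigid surface of general type. It is projective. Spread it out over a $\overline{\mathbb Q}$-variety. By rigidity, all nearby fibres are isomorphic to $S$, and algebraic points are dense in the base. So $S$ is defined over $\overline{\mathbb Q}$. The universal deformation ring commutes with extension of the ground field, so it is defined over $\overline{\mathbb Q}$ too. ∎
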